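\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{choice}[thm]{Choice}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assu}[thm]{Assumption}
\newtheorem{ques}[thm]{Question}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
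\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\nrd}{\mathrm{nrd}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Nm}{\mathbf{N}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Gross points and Hecke fields]{Gross points and the generation of Hecke fields by anticyclotomic $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Hecke field generation problem for ring class twists of modular forms. For a newform of even weight and trivial character and an imaginary quadratic field, we consider the twists whose conductors are supported on a fixed finite set of primes. With finitely many exceptions, each non-zero algebraic central value generates over $\Q$ the coefficient field of its Rankin--Selberg $L$-function. We deduce this from a stronger statement: a bounded number of inequivalent non-zero central values of large conductor are linearly independent over any given number field. The results hold for Hilbert modular forms along primes of degree one with distinct residue characteristics. The proof combines the $p$-adic dynamics of Gross points with the six exponentials theorem.
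\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
By the work of Shimura, a critical value of a modular $L$-function, divided by a period, belongs to the field generated by the coefficients of the $L$-function. The \emph{Hecke field generation problem} asks whether the value generates this field. Luo and Ramakrishnan \cite{LR} studied it for cyclotomic twists using infinitely many values at once, and Sun \cite{Sun} showed that a single twist suffices. Blomer, Burungale, Michel and Min \cite{BBMM} recently treated the square of the absolute value of such a twist.

This article concerns anticyclotomic twists. Here the $L$-function has degree four and does not factor in general. The theorems of Vatsal \cite{Va} and Cornut--Vatsal \cite{CV07} give the non-vanishing of the central values when the root number is $+1$. They leave open the following question.

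\begin{ques}\label{ques:main}
Does a single central value of a modular form, twisted by a ring class character of large conductor, generate the Hecke field of the twist?
\end{ques}

We show that the answer is yes in ring class towers. The question asks whether a central value can be equal to one of its Galois conjugates for no formal reason. We exclude much more, namely every linear relation of bounded length among inequivalent central values.

The argument has three steps. A linear relation propagates along a Galois orbit of characters, so it yields a relation among the Fourier coefficients of the central values along the orbit. By Waldspurger's formula, these coefficients are correlations between Gross points and their translates. Ratner's theorem shows that only translations by fixed ideals survive in the limit. Finally, the $p$-adic six exponentials theorem shows that the surviving frequencies of two characters hardly overlap, unless a fixed power of one character equals a fixed power of the other. That case is settled by comparing Hecke eigenvalues.

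\subsection{The setting}\label{subsec:setting}
Let $F$ be a totally real field with adele ring $\A$. Let $K/F$ be a totally imaginary quadratic extension, $\eta$ its quadratic character, and $T$ the torus $K^\times/F^\times$ over $F$. A \textbf{ring class character} is a character of finite order of the compact group $[T]=T(F)\backslash T(\A)$. We fix a finite non-empty set $S$ of primes of $F$.

\begin{assu}\label{assu:S}
Each $\fp\in S$ satisfies $F_\fp=\Q_p$, and the primes in $S$ have distinct residue characteristics $p$.
\end{assu}

For $F=\Q$, this is no restriction. Fix an ideal $\fc$ prime to $S$ and put $\cO_\fc=\cO_F+\fc\cO_K$. Let $\cX=\cX(S,\fc)$ be the group of ring class characters which are trivial on $\cO_{\fc,v}^\times$ for all finite $v\notin S$.

By a \textbf{newform} we mean a cuspidal automorphic representation $\pi$ of $\mathrm{PGL}_2(\A)$ whose archimedean components are discrete series. Thus $\pi$ comes from a Hilbert newform of trivial character, of any level and any even weights $\geq 2$. Let $\pi_K$ be its base change to $K$, and put
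$$L(s,\pi,\chi)=L(s,\pi_K\otimes\chi).$$
Our $L$-functions have no archimedean factors and their center is $s=\frac12$. The \textbf{Hecke field} $\Q(\pi,\chi)$ is the number field generated by the coefficients of $L(s-\frac12,\pi,\chi)$, written as a Dirichlet series over the ideals of $F$. An automorphism $\sigma$ of $\CC$ sends these coefficients to those of $(\pi^\sigma,\chi^\sigma)$.

\begin{thm}[Shimura]\label{thm:shimura}
There is a constant $C_\pi\neq0$, depending only on $K$ and the Galois orbit of $\pi$, such that the numbers
$$\cL(\pi,\chi):=C_\pi\cdot\frac{L(\frac12,\pi,\chi)}{L(1,\pi,\Ad)}$$
are algebraic and satisfy $\sigma(\cL(\pi,\chi))=\cL(\pi^\sigma,\chi^\sigma)$ for all $\sigma\in\mathrm{Aut}(\CC)$. If $F=\Q$, we may take $C_\pi=\zeta(2)/L(1,\eta)$.
\end{thm}

This is \cite[Theorem 3]{Sh76} and \cite[Theorem 4.2]{Sh78}, applied to $\pi$ and the theta series of $\chi$. We have expressed the Petersson norm through $L(1,\pi,\Ad)$. The two normalizations differ by a constant and by finitely many Euler factors, which are non-zero and Galois equivariant.

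\subsection{The answer to Question \ref{ques:main}}

\begin{thm}\label{thm:generation}
Let $\pi$ be a newform. For all but finitely many $\chi\in\cX$ with $L(\frac12,\pi,\chi)\neq0$, we have
$$\Q\bigl(\cL(\pi,\chi)\bigr)=\Q(\pi,\chi).$$
If $\pi\not\simeq\pi\otimes\eta$, the equality holds for all but finitely many $\chi\in\cX$ of root number $+1$.
\end{thm}

\begin{rem}[on the hypotheses]
The form may have complex multiplication or inner twists. The primes in $S$ may divide $2$, the level, or the discriminant of $K/F$. When the root number is $-1$, the central value is zero.
\end{rem}

\begin{cor}\label{cor:elliptic}
Let $E/\Q$ be an elliptic curve whose conductor $N_E$ is prime to the discriminant $D_K$ of an imaginary quadratic field $K$, and suppose $\eta(-N_E)=1$. Let $p\nmid 2N_E$, and let $\Omega_E$ be the area of the N\'eron lattice of $E$. If $\chi$ is a character of order $p^n$ of the anticyclotomic $\Z_p$-extension of $K$ and $n$ is large, then
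$$\Q\left(\frac{\sqrt{|D_K|}\cdot L(E/K,\chi,1)}{\Omega_E}\right)=\Q(\mu_{p^n})^+ .$$
\end{cor}

\subsection{Linear independence of central values}
We call two pairs $(\pi,\chi)$ and $(\pi',\chi')$ \textbf{equivalent} if $\pi_K\otimes\chi\simeq\pi'_K\otimes\chi'^{\pm1}$ for one of the two signs. Equivalent pairs have the same $L$-function. Our main result is the following.

\begin{thm}\label{thm:independence}
Let $\Pi$ be a finite set of newforms, $M$ a number field, and $r_0\geq1$. There is a finite set $\cE\subset\cX$ with the following property. Let $r\le r_0$, and let $(\pi_1,\chi_1),\dots,(\pi_r,\chi_r)\in\Pi\times(\cX\smallsetminus\cE)$ be pairwise inequivalent pairs with non-zero central values. Then
$$1,\ \cL(\pi_1,\chi_1),\ \dots,\ \cL(\pi_r,\chi_r)$$
are linearly independent over $M$.
\end{thm}

The characters $\chi_j$ vary independently of each other, and the coefficients of a relation are not bounded in any way. As a special case, one central value determines the $L$-function.

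\begin{cor}\label{cor:determination}
Let $\pi,\pi'$ be newforms and $c\in\CC^\times$. Apart from finitely many $(\chi,\chi')\in\cX^2$, the equality $L(\frac12,\pi,\chi)=c\cdot L(\frac12,\pi',\chi')\neq0$ implies that $(\pi,\chi)$ and $(\pi',\chi')$ are equivalent.
\end{cor}

\subsection{Comparison with earlier work}
\begin{itemize}
\item In \cite{LR}, an elliptic newform is recovered from the collection of its cyclotomic twisted values, and so is its Hecke field over $\Q(\mu_{p^\infty})$. Generation by a single cyclotomic twist is proved in \cite{Sun}. See \cite{KS} for the case of Hecke $L$-functions of totally real fields.
\item The closest result is that of \cite{BBMM}. Under hypotheses on an elliptic newform $f$, they prove that $|L^{\mathrm{alg}}(\frac12,f\otimes\chi)|^2$ generates the Hecke field over $\Q(\mu_p)$, for Dirichlet characters $\chi$ of $p$-power order and large $p$-power conductor. As in \cite{LR} and \cite{BBMM}, we use twisted moments over Galois orbits, a method which goes back to Rohrlich \cite{Ro}. We know of no earlier generation theorem for ring class twists, even for one elliptic curve, and of no earlier form of Theorem \ref{thm:independence} for them.
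\item The use of Ratner's theorem for Gross points is due to Vatsal \cite{Va} and was developed in \cite{CV05}, \cite{CV07}. Corollary \ref{cor:nonvanishing} is a form of their non-vanishing theorem. They compare Gross points with their translates by \emph{fixed} Galois elements, whereas we need translates which \emph{vary} with the conductor.
\item The statement we need for varying translates (Theorem \ref{thm:mixing}) is a case of the mixing conjecture of Michel and Venkatesh \cite{MV}. See \cite{Kh} and \cite{BBK} for results on this conjecture. Over $\Q$, a proof for arbitrary orders is announced in the preprint \cite{Kim}, and we claim no novelty for Theorem \ref{thm:mixing} in that case. We give a direct proof over totally real fields by the linearization method of Dani--Margulis \cite{DM} and Mozes--Shah \cite{MS}.
\item Our use of the six exponentials theorem to prove the rationality of a $p$-adic exponent resembles its use by Serre \cite[Chapter III]{Se68} for abelian Galois representations.
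\end{itemize}

\subsection{Organization}
In \S\ref{sec:gross}, we set up the ring class tower and the Gross points. In \S\ref{sec:mixing}, we prove the mixing theorem. In \S\ref{sec:waldspurger}, we choose test vectors for which Waldspurger's formula is uniform on a Galois orbit. In \S\ref{sec:moments}, we compute the twisted moments. In \S\ref{sec:proofs}, we prove the results stated above. In \S\ref{sec:questions}, we list some problems which remain open.

\section{Ring class towers and Gross points}\label{sec:gross}

\subsection{Galois-theoretic setup}
Put $\Z_S=\prod_{\fp\in S}\Z_p$ and $\Q_S=\prod_{\fp\in S}\Q_p=F_S$. By Assumption \ref{assu:S}, there is an additive character $\psi$ of $\Q_S$ with kernel $\Z_S$. The group $\cX$ is the dual of
$$\cG=[T]\Big/\,T(F_\infty)\prod_{v\notin S,\,v\nmid\infty}\cO_{\fc,v}^\times .$$
Compact groups carry their Haar probability measures.

Take $\vartheta\in K_S^\times$ of trace zero, and put $D=\vartheta^2\in\Q_S^\times$. We take $\vartheta$ so small that $D\in\prod p\Z_p$. For $z\in\Z_S$, let $\tau(z)\in T(F_S)$ be the class of $1+z\vartheta$. Then
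\begin{equation}\label{eqn:grouplaw}
\tau(z)\tau(z')=\tau\left(\frac{z+z'}{1+Dzz'}\right).
\end{equation}
Thus $T_0=\tau(\Z_S)$ is a compact open subgroup, the cosets of the subgroup $\tau(n\Z_S)$ are the sets $\tau(z+n\Z_S)$, and $dz$ is the Haar measure. For small $\vartheta$, we have $T_0\simeq\Z_S$. Since $T(F)$ meets a compact subgroup of $T(\A)$ in a finite group, $T_0$ then embeds in $\cG$ as an open subgroup. Hence
$$\cG=\Delta\times\Gamma,\qquad \Delta\text{ finite},\quad\Gamma\simeq\Z_S .$$

\begin{choice}
We fix such a decomposition, and shrink $\vartheta$ so that $T_0\subset\Gamma$.
\end{choice}

Let $T^S=T(\A_f^S)$, let $T^S_c$ be its maximal compact subgroup, and put $A=T^S/T^S_c$. This is a free abelian group with one generator for each prime $\fq\notin S$ which splits in $K$. If $\fQ$ is a prime of $K$ above $\fq$, the generator is, up to sign, the class of a uniformizer $\varpi_\fQ$ of $K_\fQ$.

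\begin{lem}\label{lem:rational}
Let $\xi\in T^S$, and let $h>0$ be a multiple of $[\cG:T_0]$. The image of $\xi^h$ in $\cG$ is $\alpha_S^{-1}\in T_0$ for some $\alpha\in T(F)$. If $\xi\in T^S_c$, this image is trivial. If $\xi\notin T^S_c$, its component at every $\fp\in S$ is non-trivial.
\end{lem}
\begin{proof}
Write $\xi^h=\alpha kt$ with $\alpha\in T(F)$, $k\in T(F_\infty)\prod_{v\notin S}\cO_{\fc,v}^\times$ and $t\in T_0$. The components at $S$ give $t=\alpha_S^{-1}$. The other components show that $\alpha$ and $\xi^h$ have the same class in $A$. If this class is zero, then $\alpha$ lies in a compact subgroup of $T(\A)$ and has finite order, so $t=1$. Otherwise $\alpha\neq1$, and $T(F)$ embeds in each $T(F_\fp)$.
\end{proof}

In particular, $\xi\in T^S$ maps into $\Delta$ if and only if $\xi\in T^S_c$. We write $\Delta_0\subset\Delta$ for the image of $T^S_c$.

\subsection{Sequences of characters}
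The \textbf{level} $N(\chi)$ of $\chi\in\cX$ is the order of $\chi|_{T_0}$. There are finitely many characters of each level.

\begin{notation}
To avoid repeated passage to subsequences, we fix a non-principal ultrafilter on the set of indices $i\geq1$. The words ``limit'', ``bounded'' and ``almost all $i$'' refer to it. A sequence in a compact space has a limit, and a sequence in a finite set is constant for almost all $i$. We often omit the index $i$.
\end{notation}

\begin{defn}[Deep sequences]
A sequence $\chi_i\in\cX(S,\fc)$, of levels $N_i$, is \textbf{deep} if $\mathrm{ord}_p(N_i)\to\infty$ for every $\fp\in S$.
\end{defn}

\begin{rem}[on the reduction to deep sequences]\label{rem:deep}
Suppose only that $N_i\to\infty$. Let $S'$ be the non-empty set of $\fp\in S$ with $\mathrm{ord}_p(N_i)\to\infty$. The conductors are bounded at the other primes. Hence $\chi_i$ is a deep sequence in $\cX(S',\fc')$ for some $\fc'$.
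\end{rem}

Let $\chi_i$ be deep and $Q\geq1$ an integer. By \eqref{eqn:grouplaw}, the function $s\mapsto\chi_i(\tau(N_is))$ is a character of $Q^{-1}\Z_S$ with kernel $\Z_S$, once $N_i$ is sufficiently divisible. So there is $y_0\in\Z_S^\times$ such that, for almost all $i$,
\begin{equation}\label{eqn:window}
\chi_i(\tau(N_is))=\psi(y_0s)\qquad(s\in Q^{-1}\Z_S).
\end{equation}

\begin{defn}[Small sequences]
A sequence $h_i\in\cG$ is \textbf{small}, with respect to $N_i$, if there are $\xi\in T^S$ and a bounded sequence $s_i\in\Q_S$ such that $h_i=\xi\cdot\tau(N_is_i)$ in $\cG$ for almost all $i$.
\end{defn}

\subsection{The Gross points}\label{subsec:gross}
Let $B$ be a totally definite quaternion algebra over $F$ which contains $K$ and splits at $S$. Put $G=B^\times/F^\times$. The space $[G]=G(F)\backslash G(\A)$ is compact.

\begin{choice}
We identify $B_S$ with $\mathrm{M}_2(\Q_S)$ so that $\vartheta=\smat01D0$, and we put
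$$\varsigma_N=\smat N001\in G(F_S),\qquad u(s)=\smat1s01 .$$
\end{choice}

The \textbf{Gross points of level $N$} are the points $y\varsigma_N\in[G]$ for $y\in[T]$ (cf.~\cite{CV05}, \cite[\S2.2]{CH}). We have
\begin{equation}\label{eqn:conjugation}
\varsigma_N^{-1}\,\tau(Ns)\,\varsigma_N=\begin{pmatrix}1&s\\ DN^2s&1\end{pmatrix}\longrightarrow u(s)\qquad\text{as }N\to0\text{ in }\Z_S,
\end{equation}
uniformly for $s$ in compact subsets of $\Q_S$.

\section{Mixing of Gross points}\label{sec:mixing}
Throughout this section, $N_i$ is a sequence of positive integers tending to $0$ in $\Z_S$, and $\varsigma=\varsigma_{N_i}$. The sign $e=\eta(\nrd\,\varsigma)$ is constant for almost all $i$. Let $\mu_e$ be the Haar measure restricted to
$$[G]^e=\{x\in[G]:\eta(\nrd\,x)=e\}$$
and normalized to have mass one. We prove the following two statements. The first is known (cf.~\cite{CV05}), and we include it in the form in which we use it.

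\begin{prop}\label{prop:equidistribution}
If $f$ is continuous on $[G]$, then $\int_{[T]}f(y\varsigma)\,dy\to\int f\,d\mu_e$.
\end{prop}

\begin{thm}\label{thm:mixing}
Let $\phi$ be a vector in the Jacquet--Langlands transfer $\pi^B$ of a newform, fixed by $T(F_\infty)\prod_{v\notin S}\cO_{\fc,v}^\times$. For $h\in\cG$, put
$$R_i(h)=\int_{[T]}\phi(yh\varsigma)\,\overline{\phi(y\varsigma)}\,dy .$$
If the sequence $h_i$ is not small, then $R_i(h_i)\to0$.
\end{thm}

\subsection{Invariant measures \`a la Ratner}
Fix $\fp\in S$, and put $H=\mathrm{SL}_2(\Q_p)$ and $U=u(\Q_p)$. Groups act diagonally on products unless we say otherwise.

\begin{thm}[{\cite[Theorem 1]{Ra}}]\label{thm:ratner}
Let $\Lambda$ be a cocompact lattice in $H^k$. Every ergodic $U$-invariant probability measure on $\Lambda\backslash H^k$ is the $L$-invariant probability measure on a closed orbit of a closed subgroup $L\subset H^k$ containing $U$.
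\end{thm}

We consider the $\sigma$-compact subsets $Z\subset Z_\fp$ of $[G]^2$ defined by
\begin{align*}
Z_\fp&=\{(x,xg):x\in[G],\ g\in G(\A),\ g_\fp\in U\},\\
Z&=\{(x,xg):x\in[G],\ g\in G(\A),\ g_S\in u(\Q_S)\}.
\end{align*}
The following lemma is a variant of the classification in \cite[\S2]{CV05}.

\begin{lem}\label{lem:rigidity}
\leavevmode
\begin{enumerate}
\item A $U$-invariant probability measure $\nu$ on $[G]$ is $H$-invariant.
\item A $U$-invariant probability measure $\nu$ on $[G]^2$ with $\nu(Z_\fp)=0$ is invariant under $H\times H$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cK$ be the product of $G(F_\infty)$ and a compact open subgroup of $G(\A_f^\fp)$. The space $[G]/\cK$ is a finite union of compact $H$-orbits. The stabilizer $\Lambda_x$ of the class of $x\in G(\A)$ is a lattice commensurable with $x_\fp^{-1}\Lambda_0x_\fp$. Here $\Lambda_0$ is the group of elements of norm one in an $\cO_F[1/\fp]$-order of $B$. We first prove both statements for the image of $\nu$ on $([G]/\cK)^k$, where $k=1,2$. Since $Z_\fp$ is stable under $\cK^2$, we may assume that this image is ergodic. Let $L$ be as in Theorem \ref{thm:ratner}.

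A subgroup of $H$ containing $U$ either equals $H$ or is upper triangular, because two distinct conjugates of $U$ generate $H$. A discrete upper triangular subgroup meets $U$ trivially, so it is abelian and lies in a torus. It is therefore not cocompact in a group containing $U$. This proves $L=H$ for $k=1$. It also shows that each $H$-orbit has no proper non-empty closed $U$-stable subset.

Let $k=2$, and let $(x,x')$ be a point of the closed orbit. By what we have just seen, the first projection $L_1$ of $L$ satisfies $\Lambda_xL_1=H$. By Baire's theorem $L_1$ is open, so $L_1=H$. The same holds for the second projection. Hence the Lie algebra of $L$ is either $\mathfrak{sl}_2\times\mathfrak{sl}_2$ or the graph of an automorphism which fixes $\mathrm{Lie}\,U$ pointwise. In the first case, $L$ meets each factor in an open normal subgroup, so $L=H^2$.

In the second case, the automorphism is conjugation by some $u\in U$, and $l_2=\pm ul_1u^{-1}$ for all $(l_1,l_2)\in L$. The group $L\cap(\Lambda_x\times\Lambda_{x'})$ is cocompact in $L$, so its projections have finite index in $\Lambda_x$ and $\Lambda_{x'}$. Therefore $\gamma=x'_\fp ux_\fp^{-1}$ commensurates $\Lambda_0$. Every subgroup of finite index of $\Lambda_0$ spans $B$ over $F$. Thus $\gamma$ normalizes $B$, and $\gamma\in G(F)$ by the Skolem--Noether theorem. This says that $(x,x')\in Z_\fp$. So the whole orbit lies in $Z_\fp$, which is excluded.

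It remains to pass to $[G]^k$. The average $\widetilde\nu$ of $\nu$ under $\cK^k$ is $H^k$-invariant by the above. For a continuous function $f\geq0$ on $\cK^k$, the convolution $\nu*f$ has a bounded $U$-invariant density with respect to $\widetilde\nu$. By the Mautner phenomenon for $H$, this density is fixed by the diagonal copy of $H$. The element $\mathrm{diag}(p,p^{-1})$ of that copy contracts or expands each root subgroup of $H^k$. By Mautner's lemma, the density is then fixed by $H^k$. We conclude by letting $f$ run through an approximate identity.
\end{proof}

\begin{lem}\label{lem:recurrence}
If a probability measure $\nu$ on $[G]^2$ is invariant under $u(\Q_S)$, then $\nu(Z_\fp\smallsetminus Z)=0$.
\end{lem}
\begin{proof}
The group $G(F)$ has no non-trivial unipotent element. So a point $(x,xg)$ of $Z_\fp$, with $g_\fp\in U$, determines $g$. This defines a Borel function $g$ on $Z_\fp$, and translation by $u(s)$ replaces $g$ by $u(-s)gu(s)$. For $\fp'\in S$, the image of $\nu|_{Z_\fp}$ under $g_{\fp'}$ is thus a finite measure on $\mathrm{PGL}_2(\Q_{p'})$ which is invariant under conjugation by $u(\Q_{p'})$. If $g_{\fp'}\notin u(\Q_{p'})$, then $u(-s)g_{\fp'}u(s)$ leaves every compact set as $s\to\infty$. By Poincar\'e recurrence, the measure is concentrated on $u(\Q_{p'})$.
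\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:equidistribution}]
Let $\nu$ be the limit of the images of $dy$ under $y\mapsto y\varsigma$. It is $U$-invariant by \eqref{eqn:conjugation}, hence $H$-invariant. Its lift to $G(\A)$ is left invariant under $G(F)$ and under the image of $H$, which is a normal subgroup. By strong approximation, $\nu$ is invariant under the norm one group $B^1(\A)$. By the norm theorem for $B$, the orbits of $B^1(\A)$ are the fibers of $\nrd:[G]\to\A^\times/F^\times\A^{\times2}$. So $\nu$ is determined by its image under $\nrd$. This image is the Haar measure on the coset $\{\eta=e\}$, because $\nrd$ maps $[T]$ onto $\ker\eta$.
\end{proof}

\subsection{Linearization: Proof of Theorem \ref{thm:mixing}}
Lift $h=h_i$ to $T(\A_f)$. Let $\nu_i$ be the image of $dy$ under $y\mapsto(y\varsigma,yh\varsigma)$, and put $\nu=\lim\nu_i$. By \eqref{eqn:conjugation}, $\nu$ is invariant under $u(\Q_S)$. It suffices to prove that $\nu(Z)=0$. Indeed, $\nu$ is then $H\times H$-invariant by Lemmas \ref{lem:rigidity} and \ref{lem:recurrence}. So $\phi_1\mapsto\int\phi_1(x')\overline{\phi(x)}\,d\nu(x,x')$ is an $H$-invariant functional on $\pi^B$. It vanishes, since $\pi_\fp$ is irreducible and infinite dimensional.

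\subsubsection{Two neighborhoods}
Fix $n\geq0$ and a set $\cC\subset G(\A^S)$ which is the product of $G(F_\infty)$ and a compact open subset of $G(\A_f^S)$. The set $Z$ is a countable union of sets of the form
$$Z(n,\cC)=\{(x,xg): g_\fp\in u(p^{-n}\Z_p)\text{ for all }\fp\in S,\ g^S\in\cC\},$$
so we have to show that $\nu(Z(n,\cC))=0$.

For $k\geq1$, let $V_\fp(n,k)\subset\mathrm{PGL}_2(\Q_p)$ be the compact open subgroup represented by the matrices $\smat abcd$ of unit determinant with
\begin{equation}\label{eqn:inequalities}
a-d\in p^k\Z_p,\qquad b\in p^{-n}\Z_p,\qquad c\in p^{n+k}\Z_p .
\end{equation}
For $l\geq1$, put
$$V'=\prod_{\fp\in S}V_\fp(n,2l+1)\ \subset\ V=\prod_{\fp\in S}V_\fp(n+l,1).$$
Each of the three bounds \eqref{eqn:inequalities} is stronger for $V'$ than for $V$ by a factor of at least $p^l$. The set $O_l=\{(x,xg):g\in V'\times\cC\}$ is open and closed, and contains $Z(n,\cC)$. We will show that
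\begin{equation}\label{eqn:goal}
\nu_i(O_l)\leq C\cdot2^{-l/2}\qquad\text{for almost all }i,
\end{equation}
with $C$ independent of $l$. This will finish the proof.

Fix $y\in T(\A)$. For $\gamma\in G(F)$, put $\beta=y^{-1}\gamma yh$, and call $\gamma$ \emph{relevant} if $\beta^S\in\cC$. For $z\in\Z_S$, put
$$f_\gamma(z)=\varsigma^{-1}\tau(z)^{-1}\beta_S\,\tau(z)\varsigma,\qquad E'_\gamma=f_\gamma^{-1}(V'),\qquad E_\gamma=f_\gamma^{-1}(V).$$
The point $(y\tau(z)\varsigma,\,y\tau(z)h\varsigma)$ lies in $O_l$ if and only if $z\in E'_\gamma$ for some relevant $\gamma$. Hence $\nu_i(O_l)$ is at most the supremum over $y$ of $\sum_\gamma\vol(E'_\gamma)$, the sum being over the relevant $\gamma$.

Cover $\cC$ by finitely many left cosets of a compact open subgroup $\cK$ of $G(\A^S)$. Suppose that $z\in E_\gamma\cap E_{\gamma'}$ and that $\gamma,\gamma'$ give the same coset. Then $\gamma^{-1}\gamma'$ lies in $G(F)\cap x'(V\times\cK)x'^{-1}$, where $x'=y\tau(z)h\varsigma$. This group is finite, and the finite subgroups of $G(F)$ have bounded order. Therefore
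\begin{equation}\label{eqn:multiplicity}
\sum_{\gamma\text{ relevant}}\vol(E_\gamma)\leq C_1,
\end{equation}
with $C_1$ independent of $l$, $i$ and $y$.

\subsubsection{The case $E_\gamma\neq\Z_S$}
The sets $E'_\gamma\subset E_\gamma$ are products of compact open sets $E'_{\gamma,\fp}\subset E_{\gamma,\fp}\subset\Z_p$. If $E_\gamma$ is not empty, we can represent $\beta_\fp$ by a matrix of unit determinant. Then the $\fp$-component of $f_\gamma(z)$ is represented by
\begin{equation}\label{eqn:polynomial}
\varsigma^{-1}(1-z\vartheta)\,\beta_\fp\,(1+z\vartheta)\varsigma .
\end{equation}
This matrix has unit determinant, and its entries are polynomials in $z$ of degree at most two. By Lagrange interpolation, a non-zero polynomial $P$ of degree at most two satisfies
$$\vol\{z\in\mathbb{B}:|P(z)|\leq\epsilon\sup\nolimits_{\mathbb{B}}|P|\}\ \ll_p\ \epsilon^{1/2}\,\vol(\mathbb{B})$$
on every ball $\mathbb{B}$.

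Suppose that $E_{\gamma,\fp}\neq\Z_p$, and decompose it into its maximal balls. For each of them, the next larger ball contains a point at which one of the three bounds defining $V$ fails. We apply the estimate on the larger ball to the corresponding polynomial, with $\epsilon=p^{-l}$. Summing over the maximal balls gives $\vol(E'_{\gamma,\fp})\ll_p p^{-l/2}\vol(E_{\gamma,\fp})$. Consequently,
$$\vol(E'_\gamma)\leq C_2\cdot2^{-l/2}\,\vol(E_\gamma)\qquad\text{whenever }E_\gamma\neq\Z_S,$$
where $C_2$ depends only on $S$. Together with \eqref{eqn:multiplicity}, this proves \eqref{eqn:goal} unless we are in the following case.

\subsubsection{The case $E_\gamma=\Z_S$}
Suppose that, for some $l$ and almost all $i$, there are $y$ and a relevant $\gamma$ with $E_\gamma=\Z_S$. We show that $h_i$ is small, contrary to the hypothesis.

The matrix $J=\mathrm{diag}(1,-1)$ anticommutes with $\vartheta$. For $\fp\in S$, write
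$$\beta_\fp=(a_1+b_1\vartheta)+(a_2+b_2\vartheta)J .$$
The upper right entry of \eqref{eqn:polynomial} is
$$N^{-1}\left((b_1-b_2)+2a_2z-D(b_1+b_2)z^2\right).$$
It is bounded on $\Z_p$ independently of $i$, and hence so are its coefficients. Thus $b_1,b_2,a_2$ are $O(|N|_p)$. Since
$$\det\beta_\fp=(a_1^2-Db_1^2)-(a_2^2-Db_2^2)$$
is a unit, $a_1$ is a unit for almost all $i$.

We now use the standard invariant of the double cosets of $T$ (cf.~\cite{Kh}). Write $g=g_++g_-$ according to $B=K\oplus K^\perp$, and put $\iota(g)=\nrd(g_-)/\nrd(g)$. This is a regular function on $G$ which is invariant under $T$ on both sides. So the element $\iota(\gamma)\in F$ equals $\iota(\beta_v)$ at every place $v$. Away from $S$ it lies in the compact set $\iota(\cC)$, and at $\fp\in S$ it is $O(|N|_p^2)$. It therefore belongs to a fixed finite subset of $F$ and tends to zero at $S$. Hence $\iota(\gamma)=0$ for almost all $i$. As $B$ is a division algebra, $\gamma\in T(F)$.

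It follows that $\beta=\gamma h$ lies in $T(\A)$ and has the same image as $h$ in $\cG$. The compact set $\cC\cap T(\A^S)$ has finite image in $\cG$, and $\beta_\fp=\tau(b_1/a_1)$ with $b_1/a_1=O(|N|_p)$. So $h_i$ is small. \qed

\section{Waldspurger's formula on a Galois orbit}\label{sec:waldspurger}

\subsection{The formula and the test vectors}
We use the following results of Waldspurger \cite{Wa}, Tunnell and Saito.

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{YZZ}}]\label{thm:waldspurger}
Suppose that $(\pi,\chi)$ has root number $+1$.
\begin{enumerate}
\item There is a unique quaternion algebra $B\supset K$ such that $\pi$ has a transfer $\pi^B$ and $\mathrm{Hom}_{T(F_v)}(\pi^B_v\otimes\chi_v,\CC)\neq0$ for all $v$. These spaces are one dimensional, and $B_v$ depends only on $(\pi_v,\chi_v)$.
\item For a pure tensor $\phi\in\pi^B$, we have
$$\left|\int_{[T]}\phi(y)\chi(y)\,dy\right|^2=C\cdot L(\tfrac12,\pi,\chi)\prod_v\frac{c_v\,I_v(\phi_v,\chi_v)}{L(\frac12,\pi_v,\chi_v)},$$
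where $I_v(\phi_v,\chi_v)=\int_{T(F_v)}\langle t\phi_v,\phi_v\rangle\chi_v(t)\,dt$. The constants $C,c_v>0$ do not depend on $\chi$ for a given $B$, and all but finitely many factors equal $1$.
\end{enumerate}
\end{thm}

Let $\pi$ be a newform and $\chi_i$ a deep sequence of root number $+1$. For almost all $i$, the restriction $\chi_i|_\Delta$ is constant. So is the restriction to $T^S_c$, which contains $T(F_v)$ for every finite non-split $v\notin S$. The algebra $B$ is totally definite, because a discrete series has no vector of weight zero. It splits at $S$, because a finite dimensional smooth representation contains only finitely many characters of $T(F_\fp)$. Hence $B$ does not depend on $i$ and is as in \S\ref{subsec:gross}.

\begin{choice}\label{choice:vector}
We choose $\phi=\otimes\phi_v\in\pi^B$, independent of $i$, as follows.
\begin{enumerate}
\item If $v\notin S$ does not split in $K$, then $\phi_v$ is a $\chi_v^{-1}$-eigenvector of $T(F_v)$.
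\item If $v\notin S$ splits, we identify $T(F_v)$ with $\{\mathrm{diag}(x,1):x\in F_v^\times\}$. Then $\chi_v$ is an unramified twist of a fixed character $\chi_v^0$, which we take to be trivial when $\chi_v$ is unramified. We let $\phi_v$ correspond to the new vector of $\pi_v\otimes\chi_v^0$.
\item If $\fp\in S$, then $\phi_\fp$ is the characteristic function of $\Z_p^\times$ in the Kirillov model with respect to $\psi$.
\end{enumerate}
For all but finitely many $v$, we make the identification in (2) compatible with a fixed maximal order of $B$ containing $\cO_K$, so that $\phi_v$ is the spherical vector.
\end{choice}

The group $T(F_\infty)T^S_c$ acts on $\phi$ by $\chi_i^{-1}$. In particular, Theorem \ref{thm:mixing} applies to $\phi$.

\subsection{Uniformity of the local factors}

\begin{prop}\label{prop:uniform}
For almost all $i$, there is $C_i>0$ such that
$$L(\tfrac12,\pi,\chi)=C_i\left|\int_{[T]}\phi(y\varsigma_{N_i})\chi(y)\,dy\right|^2$$
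for every $\chi\in\cX$ of level $N_i$ with $\chi|_\Delta=\chi_i|_\Delta$.
\end{prop}
\begin{proof}
We apply Theorem \ref{thm:waldspurger} to $\varsigma\phi$, and show that each local factor is positive and independent of $\chi$. This is clear at the non-split places outside $S$. At a split place $v\notin S$, the inner product of the Kirillov model gives
$$I_v(\phi_v,\chi_v)=\left|\int_{F_v^\times}\phi_v(x)\chi_v(x)\,d^\times x\right|^2 .$$
By the theory of new vectors, this is a positive constant times $|L(\frac12,\pi_v\otimes\chi_v)|^2=L(\frac12,\pi_v,\chi_v)$.

Let $\fp\in S$ and $n=\mathrm{ord}_p(N)$. For large $n$, we have $L(\frac12,\pi_\fp,\chi_\fp)=1$. Choose $m\geq1$ such that $\phi_\fp$ is fixed by the principal congruence subgroup of level $p^m$. The vector $w=\varsigma\phi_\fp$ is fixed by $\mathrm{diag}(\Z_p^\times,1)$, and by $\smat10x1$ for $|x|\leq p^{n-m}$. An element $t$ of $T(F_\fp)$ outside $\tau(p^{n-m}\Z_p)$ is represented by
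$$x+\vartheta=\begin{pmatrix}1&0\\x&1\end{pmatrix}\begin{pmatrix}0&1\\D-x^2&0\end{pmatrix}\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad|x|<p^{n-m}.$$
So $\langle tw,w\rangle$ depends only on $|D-x^2|$. Multiplying $t$ by $\tau(\epsilon)$, with $\epsilon\in p^{n-1}\Z_p$, multiplies $D-x^2$ by the unit $(1-D\epsilon^2)/(1+\epsilon x)^2$. Since $\chi_\fp$ is non-trivial on $\tau(p^{n-1}\Z_p)$, these $t$ contribute zero to $I_\fp(w,\chi_\fp)$.

On $\tau(p^{n-m}\Z_p)$ we use \eqref{eqn:conjugation} and \eqref{eqn:window}, where the unit $y_0$ may depend on $\chi$. Up to a fixed positive factor, we obtain
$$I_\fp(w,\chi_\fp)=p^{-n}\int_{p^{-m}\Z_p}\int_{\Z_p^\times}\psi\bigl((x+y_0)s\bigr)\,dx\,ds=p^{-n}. \qedhere$$
\end{proof}

\section{Twisted moments}\label{sec:moments}
Let $Q$ be a positive integer divisible by $\#\Delta$ and by the residue characteristics of $S$. Put $\Sigma_Q=\{t\in\widehat\Z^\times:t\equiv1\bmod Q\}$. The characters in $\cX$ take values in the group $\mu_{Q^\infty}$ of roots of unity of order dividing a power of $Q$. For $\omega\in\mu_{Q^\infty}$, we have
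\begin{equation}\label{eqn:orthogonality}
\int_{\Sigma_Q}\omega^t\,dt=\begin{cases}\omega&\text{if }\omega^Q=1,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{defn}[Twisted moments]
For $\zeta\in\mu_{Q^\infty}$, we put
$$\cM(\pi,\chi;\zeta)=\int_{\Sigma_Q}\zeta^{-t}\,L(\tfrac12,\pi,\chi^t)\,dt .$$
\end{defn}

We call a prime $\fq\notin S$ \textbf{good} if it splits in $K$ and divides neither $\fc$ nor the level of $\pi$. We write $a_\fq(\pi)$ for the coefficient of $L(s-\frac12,\pi)$ at $\fq$.

\begin{thm}\label{thm:moment}
Let $\chi_i$ be a deep sequence of root number $+1$. Suppose that $L(\frac12,\pi,\chi_i)\neq0$ for almost all $i$, or that $\pi\not\simeq\pi\otimes\eta$. There are constants $C'_i>0$ such that
$$m(\zeta):=\lim_i\ \cM(\pi,\chi_i;\zeta_i)/C_i'$$
is finite for every sequence $\zeta=(\zeta_i)$ in $\mu_{Q^\infty}$, and has the following properties.
\begin{enumerate}
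\item If $m(\zeta)\neq0$, then $\zeta_i/\chi_i(\xi)$ has bounded order for some $\xi\in T^S$.
\item Let $\xi=\varpi_{\fQ_1}\cdots\varpi_{\fQ_k}$, where $k\geq0$ and the $\fQ_j$ lie above distinct good primes $\fq_j$. If $\zeta_i=\chi_i(\xi)$, then
$$m(\zeta)=\prod_{j=1}^k\frac{a_{\fq_j}(\pi)}{\Nm\fq_j+1}.$$
\end{enumerate}
\end{thm}
\begin{proof}
Proposition \ref{prop:uniform} applies to all $\chi_i^t$ with $t\in\Sigma_Q$. Expanding the square, we get
$$L(\tfrac12,\pi,\chi_i^t)=C_i\int_\cG\chi_i(h)^tR_i(h)\,dh .$$
By \eqref{eqn:orthogonality}, it follows that
\begin{equation}\label{eqn:coset}
\cM(\pi,\chi_i;\zeta_i)=C_i\int_{Y_i}\zeta_i^{-1}\chi_i(h)R_i(h)\,dh,\qquad Y_i=\{h\in\cG:\chi_i(h)^Q=\zeta_i^Q\}.
\end{equation}
The set $Y_i$ is empty or a coset of $\ker\chi_i^Q$. Since $\chi_i$ is deep, we have
$$\ker\chi_i^Q=\Delta\times\tau(N_iQ^{-1}\Z_S)$$
for almost all $i$. We first take $C_i'=C_i\vol(\ker\chi_i^Q)$. The limit $m(\zeta)$ is finite because $\phi$ is bounded.

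Suppose that $m(\zeta)\neq0$. Then there are $h_i\in Y_i$ with $\lim R_i(h_i)\neq0$. By Theorem \ref{thm:mixing}, we have $h_i=\xi\tau(N_is_i)$ with $s_i$ bounded. As $\chi_i(\tau(N_is_i))$ has bounded order, (1) follows.

In the situation of (2), \eqref{eqn:coset} and \eqref{eqn:window} show that $m(\zeta)$ is the limit of the average of
$$\chi_i(\delta)\,\psi(y_0s)\,R_i\bigl(\xi\delta\,\tau(N_is)\bigr)$$
over $\delta\in\Delta$ and $s\in Q^{-1}\Z_S$. Suppose that $\xi\delta\tau(N_is_i)$ is small for some $s_i\in Q^{-1}\Z_S$. Passing to the limit in $\cG$, we see that $\delta$ lies in the image of $T^S$, and hence in $\Delta_0$. So the terms with $\delta\notin\Delta_0$ tend to zero, uniformly in $s$. For $\delta\in\Delta_0$, we have $\chi_i(\delta)R_i(\delta h)=R_i(h)$ by Choice \ref{choice:vector}.

Let $\phi^\flat$ be the average of $\psi(y_0s)\,u(s)\phi$ over $s\in Q^{-1}\Z_S$, and let $\langle\,,\rangle_e$ be the inner product of $L^2(\mu_e)$. By \eqref{eqn:conjugation} and Proposition \ref{prop:equidistribution},
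$$[\Delta:\Delta_0]\cdot m(\zeta)=\langle\xi\phi^\flat,\phi\rangle_e=\langle\xi\phi^\flat,\phi^\flat\rangle_e .$$
The last equality holds because $\mu_e$ is invariant under $u(\Q_S)$. It is also invariant under $G(F_\fq)$ for good $\fq$, since $\eta_\fq=1$, and $\phi^\flat$ is spherical at $\fq$. We may therefore replace $\varpi_\fQ$ by the average over its double coset, which acts on $\phi^\flat$ by $a_\fq(\pi)/(\Nm\fq+1)$. This gives
$$m(\zeta)=\frac{\langle\phi^\flat,\phi^\flat\rangle_e}{[\Delta:\Delta_0]}\ \prod_{j=1}^k\frac{a_{\fq_j}(\pi)}{\Nm\fq_j+1}.$$

It remains to prove that $\langle\phi^\flat,\phi^\flat\rangle_e>0$, for then we can rescale $C_i'$. We have $\phi^\flat\neq0$, since its Kirillov function at $S$ is the characteristic function of $-y_0+Q\Z_S$. Suppose that $\phi^\flat$ vanishes on $[G]^e$. Then $(\eta\circ\nrd)\cdot\phi^\flat=-e\phi^\flat$, so $\pi\simeq\pi\otimes\eta$. Moreover, all the points $y\varsigma$ lie in $[G]^e$, so averaging over $\tau(N_iQ^{-1}\Z_S)$ gives
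$$\int_{[T]}\phi(y\varsigma)\chi_i(y)\,dy=\int_{[T]}\phi^\flat(y\varsigma)\chi_i(y)\,dy=0 .$$
Thus $L(\frac12,\pi,\chi_i)=0$ as well. This contradicts the hypothesis.
\end{proof}

If $M$ is a number field with $M\cap\Q^{\mathrm{ab}}\subset\Q(\mu_Q)$, then every $t\in\Sigma_Q$ is induced on roots of unity by some $\sigma_t\in\mathrm{Aut}(\CC/M)$. If $M$ also contains the coefficient field of $\pi$, then Theorem \ref{thm:shimura} gives
\begin{equation}\label{eqn:galois}
\sigma_t\bigl(\cL(\pi,\chi)\bigr)=\cL(\pi,\chi^t).
\end{equation}

\begin{cor}[{cf.~\cite{Va}, \cite{CV07}}]\label{cor:nonvanishing}
If $\pi\not\simeq\pi\otimes\eta$, then $L(\frac12,\pi,\chi)\neq0$ for all but finitely many $\chi\in\cX$ of root number $+1$.
\end{cor}
\begin{proof}
Otherwise, by Remark \ref{rem:deep}, there is a deep sequence of root number $+1$ with vanishing central values. For a suitable $Q$, \eqref{eqn:galois} gives $\cM(\pi,\chi_i;1)=0$. But $m(1)=1$ by Theorem \ref{thm:moment}.(2).
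\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\subsection{Comparison of two sequences of characters}
Let $\mathcal{Z}$ be the group of sequences of roots of unity, modulo the sequences of bounded order. It is torsion-free, and we write it additively. By Lemma \ref{lem:rational}, a deep sequence $\chi$ in $\cX(S,\fc)$ defines a homomorphism
$$\theta_\chi:A\to\mathcal{Z},\qquad\xi\mapsto(\chi_i(\xi))_i .$$
The same lemma shows that, for $\xi\neq0$, the $p$-primary part of $\chi_i(\xi)$ has unbounded order exactly when $p$ lies below $S$. In particular, $\theta_\chi$ is injective. Theorem \ref{thm:moment}.(1) says that $m$ is supported on its image.

\begin{thm}[Six exponentials theorem, \cite{Se66}]\label{thm:six}
Consider a $2\times3$ matrix whose entries are $p$-adic logarithms of algebraic numbers close to $1$. If its rows are linearly independent over $\Q$ and its columns are linearly independent over $\Q$, then it has rank two.
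\end{thm}

\begin{prop}\label{prop:commensurable}
Let $\chi$ and $\chi'$ be deep sequences in $\cX(S,\fc)$ and $\cX(S',\fc')$, where $S\cup S'$ satisfies Assumption \ref{assu:S}. Suppose that the images of $\theta_\chi$ and $\theta_{\chi'}$ meet in a group of rank at least three. Then $S=S'$, and there are non-zero integers $a,b$ such that $\chi_i^b=\chi_i'^{\,a}$ for almost all $i$.
\end{prop}
\begin{proof}
A non-zero element of the image of $\theta_\chi$ determines $S$, so $S=S'$. Passing to a common multiple, we may assume that $\fc=\fc'$. Choose $\xi_1,\xi_2,\xi_3\in T^S$ which are independent in $A$, and $\xi_l'\in T^S$ with $\theta_\chi(\xi_l)=\theta_{\chi'}(\xi'_l)$. After raising all six elements to a common power, we may assume that $\chi_i(\xi_l)=\chi'_i(\xi'_l)$ for almost all $i$, and that their images in $\cG$ are elements of $T_0$ which come from $T(F)$.

Fix $\fp\in S$ and a homomorphism $K_\fp\to\overline\Q_p$. A constant multiple of $t\mapsto\log_p(t/\overline t)$ identifies the $\fp$-component of $T_0$ with $\Z_p$. Let $x_l,x'_l\in\Z_p$ correspond to $\xi_l,\xi'_l$. Up to a common factor, these are logarithms of algebraic numbers. By Lemma \ref{lem:rational}, the resulting homomorphism $A\to\Q_p$ is injective. So $x_1,x_2,x_3$ are linearly independent over $\Q$, and the $x'_l$ are non-zero.

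On this copy of $\Z_p$, write $\chi_i(x)=\psi(\omega_ix)$ and $\chi'_i(x)=\psi(\omega'_ix)$. The elements $\omega_i,\omega_i'\in\Q_p/\Z_p$ have unbounded order. The $p$-primary part of the equality $\chi_i(\xi_l)=\chi_i'(\xi'_l)$ reads $\omega_ix_l=\omega_i'x_l'$. Hence
$$\omega_i\,(x_lx_1'-x_1x_l')=\omega_i'\,(x_l'x_1'-x_1'x_l')=0,$$
and therefore $x_lx_1'=x_1x_l'$. The matrix with rows $(x_l)$ and $(x_l')$ thus has rank one. By Theorem \ref{thm:six}, there are non-zero integers $a,b$ with $ax_l=bx_l'$.

By injectivity, $a\xi_1=b\xi_1'$ in $A$. So we may use the same $a,b$ for all $\fp\in S$. We now have
$$(b\omega_i-a\omega_i')\,x_1=\omega'_i\,(bx_1'-ax_1)=0 .$$
Hence $\chi_i^b/\chi_i'^{\,a}$ has bounded order on $T_0$, and so on $\cG$. We conclude by multiplying $a$ and $b$ by this order.
\end{proof}

We call $\chi$ and $\chi'$ \textbf{commensurable} if they satisfy the conclusion of Proposition \ref{prop:commensurable}. This is an equivalence relation, and it implies $\theta_{\chi'}=(b/a)\,\theta_\chi$ as maps $A\to\mathcal{Z}\otimes\Q$.

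\subsection{Linear independence: Proof of Theorem \ref{thm:independence}}
We may assume that $M$ contains the coefficient fields of all the members of $\Pi$. Suppose that the theorem fails. Then there are newforms $\pi_1,\dots,\pi_r\in\Pi$, and sequences $\chi_j=(\chi_{j,i})_i$ of levels tending to infinity, with the following properties. For almost all $i$, the pairs $(\pi_j,\chi_{j,i})$ are pairwise inequivalent, their central values are non-zero, and there is a non-trivial relation
\begin{equation}\label{eqn:relation}
c_{0,i}+\sum_{j=1}^rc_{j,i}\,\cL(\pi_j,\chi_{j,i})=0,\qquad c_{j,i}\in M .
\end{equation}
The coefficients $c_{1,i},\dots,c_{r,i}$ cannot all be zero. By Remark \ref{rem:deep}, each $\chi_j$ is deep in some $\cX(S_j,\fc_j)$ with $S_j\subset S$. Let $\Delta_j$, $A_j$ and $\theta_j=\theta_{\chi_j}$ be the corresponding objects.

\subsubsection{A relation among the moments}
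Inverting a character changes neither the central value nor the equivalence class of the pair. So we may arrange that $\chi_k/\chi_j$ has bounded order whenever one of $\chi_k\chi_j^{\pm1}$ does. In that case, $\chi_{k,i}/\chi_{j,i}$ is a fixed character for almost all $i$. Choose $Q$ divisible by the orders of these characters, by all the $\#\Delta_j$, and by the residue characteristics of $S$, and such that $M\cap\Q^{\mathrm{ab}}\subset\Q(\mu_Q)$.

Let $\zeta$ be a sequence in $\mu_{Q^\infty}$ of unbounded order. We apply $\sigma_t$ to \eqref{eqn:relation}, multiply by $\zeta_i^{-t}$, and integrate over $t\in\Sigma_Q$. The constant term disappears by \eqref{eqn:orthogonality}, and \eqref{eqn:galois} gives
$$\sum_{j=1}^r\frac{c_{j,i}\,C_{\pi_j}\,C'_{j,i}}{L(1,\pi_j,\Ad)}\cdot\frac{\cM(\pi_j,\chi_{j,i};\zeta_i)}{C'_{j,i}}=0,$$
where the $C'_{j,i}$ are the constants of Theorem \ref{thm:moment}. We divide the first factors by the largest of their absolute values and pass to the limit. This yields complex numbers $c_j$, not all zero and independent of $\zeta$, such that
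\begin{equation}\label{eqn:limit}
\sum_{j=1}^rc_j\,m_j(\zeta)=0 .
\end{equation}
We discard the indices with $c_j=0$.

\subsubsection{Isolating one sequence of characters}
Fix a commensurability class among the remaining $\chi_j$. The maps $\theta_k$ in this class are rational multiples of each other. We renumber so that the class contains $\chi_1$, and so that $\theta_k=r_k\theta_1$ with $|r_k|\geq1$ for each member $\chi_k$. Let $J_0$ be the set of indices $k$ in the class with $|r_k|=1$. For $k\in J_0$, we have $\chi_k=\chi_1\rho_k$ for a fixed character $\rho_k$ with $\rho_k^Q=1$.

If $\chi_k$ is not commensurable with $\chi_1$, then $\theta_1^{-1}(\theta_k(A_k))$ has rank at most two by Proposition \ref{prop:commensurable}. Its elements therefore involve only finitely many primes. Let $\mathcal{P}$ be the set of primes outside $S$ which are good for all $j$ and occur in none of these subgroups. It contains all but finitely many of the primes which split in $K$.

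Let $\xi$ be a non-empty product of uniformizers $\varpi_\fQ$ above distinct primes of $\mathcal{P}$, and put $\zeta_i=\chi_{1,i}(\xi)$. This sequence has unbounded order. We compute the terms of \eqref{eqn:limit} by Theorem \ref{thm:moment}.
\begin{itemize}
\item If $\chi_k$ is not commensurable with $\chi_1$, then $m_k(\zeta)=0$ by the choice of $\mathcal{P}$.
\item If $|r_k|>1$, then $m_k(\zeta)=0$. Indeed, $\theta_1(\xi)=\theta_k(\xi')$ would give $\xi=r_k\xi'$ in $A_1\otimes\Q$. This is impossible, as the non-zero coordinates of $\xi$ are $\pm1$.
\item If $k\in J_0$, then $\zeta_i^{-t}=\rho_k(\xi)\chi_{k,i}(\xi)^{-t}$ for $t\in\Sigma_Q$. So $m_k(\zeta)$ is $\rho_k(\xi)$ times the product in Theorem \ref{thm:moment}.(2).
\end{itemize}
For $\fQ$ above $\fq\in\mathcal{P}$, put $g_k(\fQ)=\rho_k(\varpi_\fQ)\,a_\fq(\pi_k)$. We have shown that
\begin{equation}\label{eqn:multiplicative}
\sum_{k\in J_0}c_k\prod_{\fQ\in I}g_k(\fQ)=0
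\end{equation}
for every finite non-empty set $I$ of primes of $K$ above distinct primes of $\mathcal{P}$.

\subsubsection{Comparison of Hecke eigenvalues}
The number $g_k(\fQ)$ is the Hecke eigenvalue of $\pi_{k,K}\otimes\rho_k$ at $\fQ$. By \cite{Ta}, it is the trace of Frobenius in a semisimple two dimensional $\ell$-adic representation of $\mathrm{Gal}(\overline K/K)$. The primes above $\mathcal{P}$ have density one in $K$. By Chebotarev's theorem, $g_1(\fQ)\neq0$ for infinitely many $\fQ$.

Let $k\in J_0$ with $k\neq1$. If $g_k(\fQ)=g_1(\fQ)$ for all but finitely many $\fQ$, then the two Galois representations are isomorphic. Strong multiplicity one then gives $\pi_{k,K}\otimes\rho_k\simeq\pi_{1,K}$, so $(\pi_k,\chi_{k,i})$ and $(\pi_1,\chi_{1,i})$ are equivalent. This is excluded.

We can therefore choose primes $\fQ_l$, for $l\in J_0$, above distinct primes of $\mathcal{P}$, such that $g_1(\fQ_1)\neq0$ and $g_1(\fQ_l)\neq g_l(\fQ_l)$ for $l\neq1$. Expanding the product and using \eqref{eqn:multiplicative}, we obtain
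$$\sum_{k\in J_0}c_k\,g_k(\fQ_1)\prod_{l\in J_0,\ l\neq1}\bigl(g_k(\fQ_l)-g_l(\fQ_l)\bigr)=0 .$$
The terms with $k\neq1$ are zero, and the term with $k=1$ is not. This contradiction proves the theorem. \qed

\subsection{Generation of Hecke fields}

\begin{lem}\label{lem:equivalent}
If $(\pi,\chi)$ and $(\pi',\chi')$ are equivalent, then $\chi^2=\chi'^{\pm2}$, the Dirichlet series $L(s,\pi,\chi)$ and $L(s,\pi',\chi')$ over $F$ are equal, and $L(s,\pi,\Ad)=L(s,\pi',\Ad)$.
\end{lem}
\begin{proof}
The non-trivial automorphism of $K/F$ inverts ring class characters and fixes $\pi'_K$. This gives the equality of the Dirichlet series, and allows us to assume that $\pi_K\simeq\pi'_K\otimes\rho$ with $\rho=\chi'/\chi$. The central characters give $\rho^2=1$. So $\rho$ is Galois invariant, and $\rho=\varepsilon\circ\mathrm{N}_{K/F}$ for a Hecke character $\varepsilon$ of $F$. Now $\pi$ and $\pi'\otimes\varepsilon$ have the same base change. By \cite{La}, they differ by a twist by $1$ or $\eta$. The adjoint $L$-function is invariant under twists.
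\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generation}]
Let $\Pi$ be the Galois orbit of $\pi$. Let $M$ be a number field containing those of the ratios $L(1,\pi,\Ad)/L(1,\pi',\Ad)$, for $\pi'\in\Pi$, which are algebraic. Let $\cE$ be given by Theorem \ref{thm:independence} with $r_0=2$, enlarged so that it is Galois stable. Take $\chi\notin\cE$ with non-zero central value, and $\sigma\in\mathrm{Aut}(\CC)$. We claim that the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $\sigma$ fixes $\cL(\pi,\chi)$;
\item[(b)] the pairs $(\pi^\sigma,\chi^\sigma)$ and $(\pi,\chi)$ are equivalent;
\item[(c)] $\sigma$ is the identity on $\Q(\pi,\chi)$.
\end{enumerate}
By Lemma \ref{lem:equivalent} and Theorem \ref{thm:shimura}, (b) implies (a) and (c). Conversely, consider the algebraic number $\cL(\pi^\sigma,\chi^\sigma)/\cL(\pi,\chi)$. It equals $1$ under (a), and it equals $L(1,\pi,\Ad)/L(1,\pi^\sigma,\Ad)$ under (c). In both cases it lies in $M$, so (b) holds by Theorem \ref{thm:independence}.

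The equivalence of (a) and (c) is the first assertion. The second follows from Corollary \ref{cor:nonvanishing}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
Let $\pi$ correspond to $E$. The root number is $\eta(-N_E)=1$ for all $\chi$, and $\pi\not\simeq\pi\otimes\eta$ because $(N_E,D_K)=1$. By the modular parametrization and the Rankin--Selberg formula for the Petersson norm, the number in the corollary is a non-zero rational multiple of $\cL(\pi,\chi)$. Since $\chi$ has odd order, Lemma \ref{lem:equivalent} shows that condition (b) above holds exactly when $\chi^\sigma=\chi^{\pm1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:determination}]
For all solutions, the ratio $\cL(\pi,\chi)/\cL(\pi',\chi')$ is one and the same algebraic number. Let $M$ contain it, and let $\cE$ be given by Theorem \ref{thm:independence} with $\Pi=\{\pi,\pi'\}$ and $r_0=2$. A solution with $\chi,\chi'\notin\cE$ gives equivalent pairs. If one of the two characters lies in $\cE$, then both algebraic values lie in a fixed number field. Theorem \ref{thm:independence}, applied to that field with $r_0=1$, leaves finitely many possibilities for the other character.
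\end{proof}

\section{Further questions}\label{sec:questions}

\subsection{Primes of higher degree}
Assumption \ref{assu:S} ensures that the kernel of $\chi_i^Q$ stays within a bounded distance of $\Delta$ after conjugation by $\varsigma$. If $\cG$ has $\Z_p$-rank at least two, this fails, and \eqref{eqn:coset} involves an unbounded number of essentially different translates. Our argument does not cover that case. Does Theorem \ref{thm:generation} remain true there, at least for a set of characters of density one?

\subsection{Effectivity}
Our proof does not bound the exceptional set $\cE$. A bound would follow the same lines only with a rate in Theorem \ref{thm:mixing} and a quantitative form of Theorem \ref{thm:six}. It would be interesting to know how fast $r_0$ may grow with the conductor in Theorem \ref{thm:independence}.

\subsection{Polynomial relations}
We have used only first moments, and so we control only linear relations. Can inequivalent non-zero central values of large conductor satisfy a polynomial relation of bounded degree over a fixed number field?

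\end{document}
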